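\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\one}{\mathbb{I}}
\DeclareMathOperator{\low}{low}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Strict majority bootstrap percolation on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the critical probability $p_c(\Z^d,r)$ above which $r$-neighbor bootstrap percolation on $\Z^d$ leaves only finite healthy clusters. For the strict majority rule $r=d+1$ we prove that it lies between $c/d$ and $C\log d/d$, whereas on the regular tree of the same degree it tends to $1/2$. More generally, we show that $p_c(\Z^d,d+s)=(1+o(1))s/d$ whenever $\log d\ll s\le d$.
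\end{abstract}
\maketitle

\section{Introduction}
Bootstrap percolation goes back to the work of Chalupa, Leath, and Reich \cite{CLR} on diluted magnets. Fix a graph $G=(V,E)$ and an integer $r\ge1$, and write $\mathcal N(v)$ for the set of neighbors of $v$. A set $A_0\subseteq V$ is infected at time $0$, and the infection spreads by the rule
$$
A_i=A_{i-1}\cup\{v\in V:|\mathcal N(v)\cap A_{i-1}|\ge r\},\qquad i\ge1.
$$
Let $A_\infty=\bigcup_iA_i$, and let $W=V\setminus A_\infty$ be the set of vertices that stay healthy forever. Throughout the paper, each vertex belongs to $A_0$ independently with probability $p$. For an infinite graph $G$ we define the critical probability by
$$
p_c(G,r):=\sup\{p\in[0,1]:\pp_p(W\text{ has an infinite component})>0\}.
$$
On $\Z^d$ the set $W$ is the $(2d+1-r)$-core of the graph induced by the initially healthy vertices. The percolation of this core is the transition considered in \cite{CLR}.

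The thresholds $r\le d$ are well understood. Van Enter \cite{vE} for $d=2$, and Schonmann \cite{Sch} for all $d$, proved that $W$ is almost surely empty for every $p>0$. Attention then moved to finite boxes. After the work of Aizenman and Lebowitz \cite{AL}, Cerf and Manzo \cite{CM}, and Holroyd \cite{Hol}, the density needed to infect all of $[n]^d$ was determined by Balogh, Bollob\'as, Duminil-Copin, and Morris \cite{BBDM}. For fixed $2\le r\le d$ it equals
$$
\left(\frac{\lambda(d,r)+o(1)}{\log^{(r-1)}n}\right)^{d-r+1},
$$
where $\log^{(r-1)}$ is the $(r-1)$-fold iterated logarithm. The majority rule $r=d$ in growing dimension was studied by Balogh, Bollob\'as, and Morris \cite{BBM}. Recently Koval and Peres \cite{KP} showed that the density needed to infect the torus $\Z_n^d$ under this rule is
$$
\frac{1-\rho}{2-\rho}+o(1),\qquad\text{where }\rho=\min\{d^{-1}\log_2^*n,1\}.
$$

The situation changes at the strict majority rule $r=d+1$. When $r>d$, a healthy copy of $\{0,1\}^d$ can never be infected, so $W$ has positive density for every $p<1$, and the transition occurs at a nontrivial value of $p$. The usual guide to this value is the $2d$-regular tree $T_{2d}$, on which the model is exactly solvable \cite{CLR}. Balogh, Peres, and Pete \cite{BPP} showed that
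$$
p_c(T_{2d},r)\longrightarrow\gamma\qquad\text{if }d\to\infty\text{ and }\frac{r}{2d}\to\gamma\in(0,1).
$$
In particular the limit is $1/2$ for strict majority. Harris and Schwarz \cite{HS} developed a $1/d$ expansion around the tree for the bond version of the problem, and it suggested that the transition seen on the tree survives in high dimensions. On the other hand, Parisi and Rizzo \cite{PR} simulated the strict majority rule on $\Z^4$ and found a transition at $p\approx0.3115$, which they attributed to the growth of rare droplets. They raised the problem of confirming their findings analytically. See also Rizzo \cite{Riz}.

Two rigorous results on such thresholds are relevant here. Mitsche, P\'erez-Gim\'enez, and Pra{\l}at \cite{MPP} constructed regular graphs on which an arbitrarily small density infects every vertex under the strict majority rule. Huang and Lee \cite{HL} proved that for fixed $d\le r\le 2d$ the smallest set that infects all of $[n]^d$ has density $1-d/r+O(1/n)$.

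\emph{Overview of the results.} To our knowledge, the published results leave open where the transition of $\Z^d$ lies for $r>d$ and large $d$, and they do not decide whether $p_c(\Z^d,d+1)$ tends to $1/2$, as it does on the tree. We prove that it is $d^{-1+o(1)}$, and we give bounds that hold uniformly in $r$.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that for all sufficiently large $d$ and all integers $1\le s\le d$,
$$
\frac{\max\{c,\ s-C\sqrt s\}}{d}\le p_c(\Z^d,d+s)\le\frac{s+C\left(\sqrt{s\log d}+\log d\right)}{d}.
$$
In particular,
$$
\frac cd\le p_c(\Z^d,d+1)\le\frac{3C\log d}{d},
$$
and $p_c(\Z^d,d+s)=(1+o(1))s/d$ whenever $s/\log d\to\infty$.
\end{theorem}

The final density changes in the same window.

\begin{theorem}\label{thm:density}
Let $r=d+s$ with $1\le s\le d$.
\begin{enumerate}
\item[(i)] If $dp<s$, then $\displaystyle\pp_p(0\in A_\infty\mid 0\notin A_0)\le\frac{dp}{2(s-dp)^2}$.
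\item[(ii)] If $d$ is sufficiently large and $dp\ge s+2000\left(\sqrt{s\log d}+\log d\right)$, then almost surely all components of $W$ are finite, and $\pp_p(0\in W)\le e^{-d^2}$.
\end{enumerate}
\end{theorem}

\emph{Our Contributions.} The main contribution is the upper bound. It shows that under the strict majority rule a random minority of density $O(\log d/d)$ infects all but a fraction $e^{-d^2}$ of the lattice. The tree therefore gives the wrong answer already at leading order. When $\log d\ll s\ll d$, the critical probability is asymptotic to the extremal density $s/(d+s)$ of \cite{HL}, so a random initial set needs asymptotically no more density than the best possible one.

The second contribution is the lower bound, which proves that the healthy set percolates and not only that it is dense. For bounded $s$ our two bounds differ by a factor of order $\log d$, and we have not been able to close this gap.

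\emph{Our Proof Techniques.} The heuristic is as follows. On the tree a vertex has about $2dp$ infected neighbors, so little happens until $2dp\approx r$. On the lattice, a vertex at the front of a large growing droplet has $d$ infected neighbors behind it, and about $dp$ of the $d$ neighbors ahead of it are initially infected. Since arbitrarily large droplets occur somewhere in $\Z^d$, we expect the transition at $d+dp\approx d+s$.

The obstacle is that a droplet constantly meets vertices that it cannot infect. These deprive later vertices of their support, and the damage could accumulate. Similar difficulties arise in polluted bootstrap percolation \cite{GH}. We define \emph{traps}, which are finite sets that may remain healthy when the infection approaches from one orthant, and we prove the upper bound in three steps.

First, we show that a witness set of polynomial size with too few infected neighbors ahead of it is extremely unlikely. We count its outward infected neighbors with multiplicity and take a union bound over the witnesses. This technique was used on the hypercube by Balogh, Bollob\'as, and Morris \cite{BBM} and by Zhu \cite{Zhu}. The choice of a witness of intermediate size follows \cite{AL}.

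Second, we show that a large trap stays close to the closure of these rare sets under a more generous, oriented process, and that this closure consists of small pieces. The latter is a form of Toom's stability theorem \cite{Toom}. We include a proof because we need it for dependent errors and with explicit dependence on $d$. It uses the decomposition of a sparse set into islands \cite{Gacs,DRS} and barriers that are deformed around smaller islands \cite{BG,BBPS}.

Third, we grow boxes one face at a time, by induction on the dimension as in Schonmann \cite{Sch}. Koval and Peres \cite{KP} also use the initially infected vertices ahead of a face in such an induction. The main difference from these arguments is that our boxes never become fully infected. We maintain instead that every healthy component of the current box is a trap. This property does not deteriorate as faces are added.

The lower bound rests on the classical perimeter argument (see \cite{HL}), which we apply in expectation and in independent pieces of the lattice.

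\section{Preliminaries and Tools}
We write $e_1,\dots,e_d$ for the standard basis of $\Z^d$. Neighbors, edges and connectivity refer to the nearest-neighbor graph. Distances, diameters and Lipschitz constants refer to the supremum norm $\|\cdot\|$, and $B(x,t)=\{y\in\Z^d:\|y-x\|\le t\}$. Logarithms without a subscript are natural.

An \emph{orientation} is a vector $\sigma\in\{-1,1\}^d$. The \emph{lower neighbors} of $x$ are the vertices $x-\sigma_ie_i$, and its \emph{upper neighbors} are the vertices $x+\sigma_ie_i$, for $i\in[d]$. We let $\low^\sigma_T(x)$ denote the number of lower neighbors of $x$ in a set $T$, and $u^\sigma(x)$ the number of upper neighbors of $x$ in $A_0$.

We begin with three standard tools.

\begin{lemma}[Chernoff's bound]\label{lem:chernoff}
Let $X$ be a finite sum of independent random variables with values in $[0,M]$, and let $\mu=\ee X>0$. Then for every $t\ge0$,
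$$\pp(X\le\mu-t)\le\exp\left(-\frac{t^2}{2M\mu}\right).$$
\end{lemma}

\begin{lemma}[Harris's inequality \cite{Har}]\label{lem:harris}
If two events are increasing in $A_0$, then the probability of their intersection is at least the product of their probabilities.
\end{lemma}

\begin{lemma}[Kesten \cite{Kes}; Liggett, Schonmann, and Stacey \cite{LSS}]\label{lem:perc}\
\begin{enumerate}
\item[(i)] The critical probability of independent site percolation on $\Z^j$ is $(1+o(1))/(2j)$ as $j\to\infty$.
\item[(ii)] There is an $\epsilon_0>0$ with the following property. Suppose that each site of $\Z^2$ is open with probability at least $1-\epsilon_0$, and that the states in any two sets at distance at least $2$ are independent. Then with positive probability there is an infinite open component.
\end{enumerate}
\end{lemma}

The next two lemmas say that small subsets of $\Z^d$ are sparse. The first is well known.

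\begin{lemma}\label{lem:edges}
A set of $n\ge1$ vertices of $\Z^d$ spans at most $n\log_2n$ edges.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Split the set by a hyperplane orthogonal to a coordinate axis into parts of sizes $1\le n_1\le n_2$. The edges between the parts form a matching. Hence the number of edges is at most $n_1\log_2n_1+n_2\log_2n_2+n_1\le n\log_2n$.
\end{proof}

\begin{lemma}\label{lem:private}
Let $d$ be sufficiently large, let $\sigma$ be an orientation, and let $T\subset\Z^d$ satisfy $|T|\le d^4$. Put $H=\{z:\low_T^\sigma(z)>36\}$. Then
$$\sum_{z\in H}\low^\sigma_T(z)\le|T|\sqrt d.$$
\end{lemma}
\begin{proof}
Form a bipartite graph on disjoint copies of $T$ and $H$ by joining $y\in T$ to $z\in H$ when $y$ is a lower neighbor of $z$. Suppose that it has $m>|T|\sqrt d$ edges. We also have $m>36|H|$. Repeatedly delete vertices of $T$ of degree less than $\sqrt d/2$ and vertices of $H$ of degree less than $18$. This removes at most $|T|\sqrt d/2+18|H|<m$ edges. A nonempty subgraph therefore remains, in which the degrees on the two sides are at least $\sqrt d/2$ and $18$.

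Fix a vertex on the $T$ side of this subgraph. Consider the walks of length $18$ from it whose steps use $18$ different coordinate directions. The edges at any one vertex have different directions, so there are at least $(\sqrt d/2-18)^9$ such walks. The endpoint of a walk determines the set of its nine upward directions and the set of its nine downward directions. Therefore
$$|T|\ge\frac{(\sqrt d/2-18)^9}{(9!)^2}>d^4,$$
which is a contradiction.
\end{proof}

\section{Upper Bound}
In this section we prove Theorem~\ref{thm:density}(ii), which contains the upper bound in Theorem~\ref{thm:main}. We assume that $d$ is larger than a suitable absolute constant, that $r=d+s$, and that
\begin{equation}\label{eq:p}
\theta:=dp-s\ge2000\left(\sqrt{s\log d}+\log d\right).
\end{equation}
We first define traps and show that they are small. We then show that the healthy components of a large box are traps.

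A vertex $x\in W$ has at most $d+s-1$ neighbors in $A_\infty$. For any orientation $\sigma$, these include $u^\sigma(x)$ upper neighbors and $d-\low^\sigma_W(x)$ lower neighbors. Hence
\begin{equation}\label{eq:W}
\low_W^\sigma(x)\ge u^\sigma(x)-s+1\qquad\text{for all }x\in W.
\end{equation}
A finite, nonempty, connected set $K\subset\Z^d$ is a \emph{$\sigma$-trap} if
$$
\low_K^\sigma(x)\ge u^\sigma(x)-s+1\qquad\text{for all }x\in K.
$$
It is a \emph{trap} if it is a $\sigma$-trap for some $\sigma$. We do not require $K$ to be healthy. The event that $K$ is a trap is decreasing in $A_0$, and it depends only on the vertices within distance $1$ of $K$.

Call a connected set $T$ \emph{poor} if $d^3\le|T|\le d^4$ and, for some $\sigma$,
\begin{equation}\label{eq:poor}
\sum_{y\in T}u^\sigma(y)\le|T|\left(s+\log_2|T|\right).
\end{equation}
Let $E_0$ be the union of all poor sets. The event $x\in E_0$ is determined by $A_0\cap B(x,d^4)$.

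\begin{lemma}\label{lem:poor}
For every vertex $x$ we have $\pp(x\in E_0)\le e^{-d^3}$.
\end{lemma}
\begin{proof}
Since $dp=s+\theta$, assumption \eqref{eq:p} gives
\begin{equation}\label{eq:theta}
\frac{\theta^2}{dp}\ge\min\left\{\frac{\theta^2}{2s},\frac\theta2\right\}\ge1000\log d.
\end{equation}
Fix $\sigma$ and a set $T$ of size $n\in[d^3,d^4]$, and write $w(z)=\low^\sigma_T(z)$. Then $\sum_zw(z)=nd$, and
$$
\sum_{y\in T}u^\sigma(y)=\sum_{z\in A_0}w(z)\ge X:=\sum_{z:\,w(z)\le36}w(z)\one_{\{z\in A_0\}}.
$$
By Lemma~\ref{lem:private} and the inequality $p\sqrt d\le\sqrt{dp}$, the mean $\mu$ of $X$ satisfies
$$
n\left(dp-\sqrt{dp}\right)\le\mu\le ndp.
$$
We have $\sqrt{dp}\le\theta/4$ by \eqref{eq:theta}, and $\log_2n\le\theta/4$ by \eqref{eq:p}. Thus \eqref{eq:poor} implies $X\le\mu-n\theta/2$. By Lemma~\ref{lem:chernoff} and \eqref{eq:theta}, this has probability at most
$$
\exp\left(-\frac{n\theta^2}{288\,dp}\right)\le d^{-3.4n}.
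$$
A connected set of size $n$ containing $x$ can be encoded by a walk around one of its spanning trees, so there are at most $(2d)^{2n}$ such sets. Summing over $\sigma$, $n$ and $T$, we obtain
$$
\pp(x\in E_0)\le2^d\sum_{n\ge d^3}\left(4d^{-1.4}\right)^n\le e^{-d^3}.\qedhere
$$
\end{proof}

We now introduce the more generous process. Call a set \emph{$\sigma$-closed} if every vertex outside it has at most one lower neighbor in it. Let $G_\sigma$ be the smallest $\sigma$-closed set containing $E_0$. In other words, $G_\sigma$ is obtained from $E_0$ by repeatedly adding vertices that have two lower neighbors in the current set.

\begin{lemma}\label{lem:generous}
If $K$ is a $\sigma$-trap, then every component of $K\setminus G_\sigma$ has fewer than $d^3$ vertices.
\end{lemma}
\begin{proof}
Suppose not. Insert the vertices $y$ of $K\setminus G_\sigma$ one at a time, in nondecreasing order of $\sum_i\sigma_iy_i$, and stop when a component $T$ with at least $d^3$ vertices first appears. The last vertex was joined only to lower neighbors, so $|T|\le d(d^3-1)+1\le d^4$.

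Let $y\in T$. Its lower neighbors in $K\setminus G_\sigma$ were inserted before it, so they belong to $T$. Since $y\notin G_\sigma$, at most one of its lower neighbors is in $G_\sigma$. Therefore
$$\low^\sigma_T(y)\ge\low_K^\sigma(y)-1\ge u^\sigma(y)-s.$$
The sum of the left side over $y\in T$ is the number of edges spanned by $T$. By Lemma~\ref{lem:edges}, $T$ satisfies \eqref{eq:poor}. Hence $T\subseteq E_0\subseteq G_\sigma$, a contradiction.
\end{proof}

Define a sequence of scales by
$$
\ell_0=d^5,\qquad V_j=8d\ell_j,\qquad L_j=2^jd^3\ell_j,\qquad\ell_{j+1}=4L_j\qquad(j\ge0).
$$
Note that $\log L_j=O((j+1)^2\log d)$, with an absolute implied constant.

\begin{lemma}\label{lem:traps}
Let $x\in\Z^d$ and $k\ge0$. Then
$$
\pp(x\text{ lies in a trap of diameter greater than }4\ell_k)\le2\exp(-2^kd^3/4).
$$
Moreover, $x$ lies in a trap with at least $d^3$ vertices with probability at most $2e^{-d^3/4}$.
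\end{lemma}
\begin{proof}
We split $E_0$ into well separated islands of increasing size, and enclose each island in a closed set whose boundary avoids the smaller islands. Put
$$
E_{j+1}=\{y\in E_j:\text{there is }z\in E_j\text{ with }\ell_j<\|y-z\|\le L_j\}.
$$

\begin{claim}\label{cl:sparse}
For all $j\ge0$ we have $\pp(E_j\cap B(x,L_j)\ne\emptyset)\le\exp(-2^jd^3/4)$.
\end{claim}
\begin{proof}
The event $y\in E_j$ is determined by $A_0\cap B(y,\ell_j/2)$. This holds for $j=0$, and it follows by induction because $L_j+\ell_j/2\le\ell_{j+1}/2$. Hence $q_j:=\pp(y\in E_j)$, which does not depend on $y$, satisfies $q_{j+1}\le(2L_j+1)^dq_j^2$. By Lemma~\ref{lem:poor},
$$
q_j^{2^{-j}}\le\exp\Big(-d^3+\sum_{i\ge0}2^{-i-1}d\log(2L_i+1)\Big)=\exp\left(-d^3+O(d\log d)\right).
$$
Thus $q_j\le\exp(-2^jd^3/2)$. The claim follows, since $d\log(2L_j+1)\le2^jd^3/4$.
\end{proof}

In particular $\bigcap_jE_j=\emptyset$ almost surely, and we assume this from now on. Let $Z_j$ be a maximal subset of $E_j\setminus E_{j+1}$ whose pairwise distances exceed $\ell_j$. By the definition of $E_{j+1}$, these distances in fact exceed $L_j$. By maximality,
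\begin{equation}\label{eq:cover}
E_0\subseteq\bigcup_{j\ge0}\ \bigcup_{z\in Z_j}B(z,\ell_j).
\end{equation}
We call $B(z,V_j)$, for $z\in Z_j$, an \emph{island of level $j$}.

\begin{claim}\label{cl:barrier}
Let $k\ge0$ and let $f:\Z^d\to\mathbb R$ be $2$-Lipschitz. There is a $\frac1{2d}$-Lipschitz function $\psi:\Z^d\to[0,\ell_k]$ such that, on each island of level less than $k$, the function $f-\psi$ is either everywhere positive or everywhere negative.
\end{claim}
\begin{proof}
Set $f_k=f$. For $j=k-1,\dots,0$ in turn, obtain $f_j$ from $f_{j+1}$ by subtracting the tent
$$
y\longmapsto8V_j\max\left\{0,\ 1-\frac{2\|y-z\|}{L_j}\right\}
$$
for each $z\in Z_j$ with $|f_{j+1}(z)|\le4V_j$. The tents of one level have disjoint supports, so their sum equals their maximum. It takes values in $[0,8V_j]$ and has Lipschitz constant at most $16V_j/L_j=128\cdot2^{-j}d^{-2}$. By construction, $|f_j(z)|\ge4V_j$ for every $z\in Z_j$.

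Let $\psi=f-f_0$. Its Lipschitz constant is at most $256d^{-2}\le\frac1{2d}$. For every $j\le k$,
$$0\le f_j-f_0\le\sum_{i<j}8V_i\le\ell_j.$$
Taking $j=k$ gives $0\le\psi\le\ell_k$. For $j<k$ and $z\in Z_j$ we get $|f_0(z)|\ge4V_j-\ell_j>3V_j$. As $f_0$ is $3$-Lipschitz, it has the sign of $f_0(z)$ throughout $B(z,V_j)$.
\end{proof}

\begin{claim}\label{cl:closure}
For every $\sigma$ we have $G_\sigma\subseteq\bigcup_{j\ge0}\bigcup_{z\in Z_j}B(z,7d\ell_j)$.
\end{claim}
\begin{proof}
After reflecting the coordinates, we may take $\sigma=(1,\dots,1)$. Write $\tau(y)=y_1+\dots+y_d$. Let $z\in Z_k$. For each $i\in[d]$, apply Claim~\ref{cl:barrier} to the function
$$
y\longmapsto y_i-z_i-\frac{\tau(y-z)}{2d}-2\ell_k,
$$
and let $\phi_{z,i}$ be this function minus the resulting $\psi$. Since $\psi$ is $\frac1{2d}$-Lipschitz,
\begin{equation}\label{eq:mono}
\phi_{z,i}(y-e_m)\ge\phi_{z,i}(y)\qquad\text{for all }y\text{ and all }m\ne i.
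\end{equation}
Define
$$
\Delta_z=\{y:\tau(y-z)\ge-d\ell_k\text{ and }\phi_{z,i}(y)\le0\text{ for all }i\in[d]\}.
$$
Since $\psi\ge0$, this set contains $B(z,\ell_k)$. If $y\in\Delta_z$, then $y_i-z_i\le\tau(y-z)/(2d)+3\ell_k$ for all $i$. Summing over $i$ gives $\tau(y-z)\le6d\ell_k$, and so $y_i-z_i\le6\ell_k$ for all $i$. The lower bound on $\tau(y-z)$ then gives $y_i-z_i\ge-7d\ell_k$. Thus
\begin{equation}\label{eq:simplex}
B(z,\ell_k)\subseteq\Delta_z\subseteq B(z,7d\ell_k).
\end{equation}

Let $X_k=\bigcup_{j<k}\bigcup_{z\in Z_j}\Delta_z$. We show by induction that $X_k$ is $\sigma$-closed. This is clear for $X_0=\emptyset$. Suppose that $X_k$ is $\sigma$-closed and that some $y\notin X_{k+1}$ has two lower neighbors $y',y''\in X_{k+1}$. They are not both in $X_k$, so we may assume that $y'\in\Delta_z$ with $z\in Z_k$. Since $\tau(y)>\tau(y')$ and $y\notin\Delta_z$, we have $\phi_{z,i}(y)>0$ for some $i$. By \eqref{eq:mono}, $y'=y-e_i$ and
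$$\phi_{z,i}(y')\le0<\phi_{z,i}(y'').$$
In particular $y''\notin\Delta_z$. Nor is $y''$ in $\Delta_{z'}$ for another $z'\in Z_k$, by \eqref{eq:simplex} and because $L_k>14d\ell_k+1$. Hence $y''\in X_k$. By \eqref{eq:simplex} again, $y'$ and $y''$ lie in a common island of level less than $k$. This contradicts the choice of $\phi_{z,i}$.

The increasing union $\bigcup_kX_k$ is therefore $\sigma$-closed. It contains $E_0$ by \eqref{eq:cover} and \eqref{eq:simplex}, so it contains $G_\sigma$.
\end{proof}

We return to the lemma. By Claim~\ref{cl:sparse}, with probability at least $1-2\exp(-2^kd^3/4)$ we have
\begin{equation}\label{eq:clear}
E_j\cap B(x,L_j)=\emptyset\qquad\text{for all }j\ge k.
\end{equation}
Assume this. Since $2\ell_k+V_j\le L_j$ for $j\ge k$, no island of level at least $k$ meets $B(x,2\ell_k)$.

Let $K$ be a $\sigma$-trap containing $x$. If $|K|<d^3$, then its diameter is less than $\ell_0$, so suppose that $|K|\ge d^3$. By Lemma~\ref{lem:generous} and the connectivity of $K$, each vertex of $K$ is within distance $d^3$ of $G_\sigma$. By Claim~\ref{cl:closure}, every edge of $K$ then has both endpoints in a common island. When $k=0$ this is impossible for an edge at $x$, which proves the second assertion.

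For general $k$, apply Claim~\ref{cl:barrier} to $f(y)=\|y-x\|-\ell_k$ and put $\phi=f-\psi$. Then $\phi(x)<0$, and $\phi>0$ outside $B(x,2\ell_k)$. If $K\not\subseteq B(x,2\ell_k)$, then $K$ has an edge $yy'$ with $\phi(y)\le0<\phi(y')$. An island containing this edge cannot have level less than $k$, by the choice of $\psi$. It cannot have level at least $k$ either, since $y\in B(x,2\ell_k)$. Hence $K\subseteq B(x,2\ell_k)$, and the first assertion follows.
\end{proof}

We turn to the growth of boxes. From now on $d$, $s$ and $p$ are fixed, and a function of $n$ is called \emph{negligible} if it is $O(n^{-a})$ for every $a>0$. Define
$$
\rho(x)=2+\sup\{\operatorname{diam}K:K\text{ is a trap containing a neighbor of }x\},
$$
where the supremum of the empty set is $0$. Every trap containing a neighbor of $x$ lies in $B(x,\rho(x)-1)$. Since $\log\ell_k=O(k^2)$, Lemma~\ref{lem:traps} shows that $\pp(\rho(x)>n)$ is negligible. In particular, $\rho$ is almost surely finite everywhere.

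Let $J\subseteq[d]$ and $n\ge2$. An \emph{$n$-box with free directions $J$} is a product $Q=I_1\times\dots\times I_d$ of integer intervals such that $|I_i|\in\{n,n+1\}$ for $i\in J$ and $|I_i|=1$ for $i\notin J$. It is a \emph{cube of side $n$} if $|I_i|=n$ for all $i\in J$. We say that $Q$ is \emph{admissible} if its vertices can be listed as $x_1,x_2,\dots$ so that the following holds. Whenever $x_t\notin A_0$, there are signs $(\sigma_i)_{i\in J}$, which may depend on $t$, such that the set $D_t=\{x_1,\dots,x_t\}$ satisfies
\begin{equation}\label{eq:adm}
y-\sigma_ie_i\in D_t\qquad\text{for all }y\in D_t\cap B(x_t,\rho(x_t)-1)\text{ and all }i\in J.
\end{equation}
A box contained in $A_0$ is admissible, and so is a box with $J=\emptyset$. Enlarging $A_0$ can only decrease $\rho$, so admissibility is an increasing event.

\begin{lemma}\label{lem:invariant}
If $Q$ is an admissible box with $J=[d]$, then every component of $W\cap Q$ is a trap.
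\end{lemma}
\begin{proof}
We show by induction on $t$ that every component of $W\cap D_t$ is a trap. If $x_t\notin W$, then nothing changes at step $t$. Otherwise $x_t\notin A_0$, and we let $\sigma$ be as in \eqref{eq:adm}. The only new component $K$ consists of $x_t$ and the components of $W\cap D_{t-1}$ that contain a neighbor of $x_t$. These are traps, so $K\subseteq B(x_t,\rho(x_t)-1)$. By \eqref{eq:adm}, all lower neighbors of a vertex $y\in K$ lie in $D_t$, and those that are in $W$ therefore belong to $K$. Thus $\low_K^\sigma(y)=\low_W^\sigma(y)$, and $K$ is a $\sigma$-trap by \eqref{eq:W}.
\end{proof}

\begin{lemma}\label{lem:face}
Let $Q$ be an admissible $m$-box with free directions $J$, and let $k\in J$ satisfy $|I_k|=m$. Extend $I_k$ by one point at either end, and let $F$ be the set of new vertices, regarded as an $m$-box with free directions $J\setminus\{k\}$. If $F$ is admissible and $\rho\le m$ on $F$, then $Q\cup F$ is admissible.
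\end{lemma}
\begin{proof}
List $Q$ first and then $F$, each in its own admissible order. Condition \eqref{eq:adm} is unchanged for the vertices of $Q$. Let $x\in F\setminus A_0$, and let $D'$ be the part of $F$ listed up to and including $x$. Keep the signs $\sigma_i$, $i\in J\setminus\{k\}$, given by the order of $F$, and choose $\sigma_k$ so that $\sigma_ke_k$ points from $Q$ to $F$. Let $y\in(Q\cup D')\cap B(x,\rho(x)-1)$.

In direction $k$, the vertex $y-\sigma_ke_k$ lies between $1$ and $\rho(x)\le m$ steps behind $F$, so it belongs to $Q$. Now let $i\in J\setminus\{k\}$. If $y\in D'$, then $y-\sigma_ie_i\in D'$ by \eqref{eq:adm} for $F$. Suppose that $y\in Q$. Applying \eqref{eq:adm} for $F$ repeatedly, starting at $x$, gives $x-\rho(x)\sigma_ie_i\in F$. Hence $I_i$ contains both $y_i$ and $x_i-\rho(x)\sigma_i$. Since $|y_i-x_i|\le\rho(x)-1$, the number $y_i-\sigma_i$ lies between these two. Thus $y-\sigma_ie_i\in Q$.
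\end{proof}

\begin{lemma}\label{lem:growth}
The probability that an $n$-box is not admissible is negligible, uniformly over all $n$-boxes.
\end{lemma}
\begin{proof}
We use induction on the number $j$ of free directions. The case $j=0$ is trivial, so let $j\ge1$. Call an $m$-box with $j-1$ free directions \emph{good} if it is admissible and $\rho\le m$ on it. This is an increasing event. By the induction hypothesis and the tail bound for $\rho$, it fails with probability at most $g(m)$, where $g$ is negligible.

Let $Q$ be an $n$-box with $j$ free directions, and consider a cube of side $N\le n$ inside $Q$ with the same free directions. We can grow the cube into $Q$ by always extending a shortest side among those that are not yet complete. Each step is of the kind described in Lemma~\ref{lem:face}, and there are at most $j$ steps for each $m\in[N,n]$. Fix one such sequence of steps for every cube. With probability at least $1-j\sum_{m\ge N}g(m)$ all the added faces are good. In that case, if the cube is admissible, then so is $Q$.

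Choose $m_0\ge2$ with $j\sum_{m\ge m_0}g(m)\le1/2$. A cube of side $m_0$ is contained in $A_0$ with probability $p^{m_0^j}$. By the previous paragraph and Lemma~\ref{lem:harris}, every cube of side at least $m_0$ is admissible with probability at least
$$c_0:=p^{m_0^j}/2>0.$$

It remains to amplify this bound. Let $n$ be large and put $N=\lfloor\sqrt n\rfloor$. Define $\rho_N$ in the same way as $\rho$, but using only the traps of diameter at most $N$. Call a box \emph{locally admissible} if it satisfies the definition of admissibility with $\rho_N$ in place of $\rho$. Since $\rho_N\le\rho$, an admissible box is locally admissible. The converse holds if $\rho\le N$ on the box, because then $\rho_N=\rho$ there. Local admissibility depends only on the vertices within distance $N+2$ of the box.

Place $\lfloor n/(5N)\rfloor$ cubes of side $N$ in $Q$ at pairwise distances greater than $2N+4$. They are locally admissible independently, each with probability at least $c_0$. The box $Q$ is admissible provided that one of these cubes is locally admissible, that $\rho\le N$ on $Q$, and that all the faces in the growth sequences of these cubes are good. Therefore
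$$
\pp(Q\text{ is not admissible})\le(1-c_0)^{\lfloor n/(5N)\rfloor}+(n+1)^d\,\pp(\rho(0)>N)+nj\sum_{m\ge N}g(m),
$$
and the right side is negligible.
\end{proof}

We can now complete the proof of the upper bound.

\begin{proof}[Proof of Theorem~\ref{thm:density}(ii)]
Suppose that $0$ lies in an infinite component of $W$. Then its component in $W\cap B(0,n)$ has diameter at least $n$. By Lemma~\ref{lem:invariant}, either the box $B(0,n)$ is not admissible, or $0$ lies in a trap of diameter at least $n$. By Lemmas~\ref{lem:growth} and~\ref{lem:traps}, the probabilities of both events tend to $0$ as $n\to\infty$. By translation invariance, almost surely all components of $W$ are finite.

A finite component $K$ of $W$ is a trap, by \eqref{eq:W}. Each of its vertices has at least $d-s+1$ neighbors in $K$, so Lemma~\ref{lem:edges} gives $\log_2|K|\ge(d-s+1)/2$. Since $p\le1$, assumption \eqref{eq:p} implies $d-s\ge2000\log d$, and hence $|K|\ge d^3$. By Lemma~\ref{lem:traps},
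$$\pp(0\in W)\le2e^{-d^3/4}\le e^{-d^2}.\qedhere$$
\end{proof}

\section{Lower Bound}
In this section we prove Theorem~\ref{thm:density}(i) and the lower bound in Theorem~\ref{thm:main}. The proofs use the fact that a newly infected vertex has more neighbors infected before it than after it, whereas the newly infected set as a whole has no such surplus. To find an infinite healthy component, we apply this in pieces of the lattice whose exteriors are declared infected.

Let $S=A_\infty\setminus A_0$. For $x\in S$, let $a_x$ be the number of neighbors of $x$ in $A_0$. Let $f_x$ and $l_x$ be the numbers of its neighbors in $S$ that are infected strictly before $x$ and strictly after $x$, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:density}(i)]
For $x\in S$ we have $a_x+f_x\ge d+s$, and therefore $l_x\le d-s$. Thus $a_x+f_x-l_x\ge2s$. By translation invariance, $\ee[f_0\one_{\{0\in S\}}]=\ee[l_0\one_{\{0\in S\}}]$. Hence
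$$\ee[(a_0-2s)\one_{\{0\in S\}}]\ge0.$$
Condition on $0\notin A_0$, and let $\delta$ be the conditional probability that $0\in S$. The number of neighbors of $0$ in $A_0$ is still $\text{Binomial}(2d,p)$. By the Cauchy--Schwarz inequality,
$$
2(s-dp)\delta\le\ee\left[(a_0-2dp)\one_{\{0\in S\}}\,\middle|\,0\notin A_0\right]\le\sqrt{2dp\,\delta}.
$$
This gives $\delta\le dp/(2(s-dp)^2)$.
\end{proof}

\begin{lemma}\label{lem:large}
There is an absolute constant $s_0$ such that, for $s_0\le s\le d$,
$$p_c(\Z^d,d+s)\ge\frac{s-3\sqrt s}{d}.$$
\end{lemma}
\begin{proof}
Let $dp=s-3\sqrt s$ and $j=\lceil\sqrt s\rceil\le2\sqrt s$. Split $\Z^d$ into the fibers $\{v\}\times\Z^{d-j}$, where $v\in\Z^j$. In each fiber separately, run the process with threshold $r-2j=(d-j)+(s-j)$. A vertex has $2j$ neighbors outside its fiber. Hence a vertex that stays healthy in the process of its fiber belongs to $W$.

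We have $(s-j)-(d-j)p\ge\sqrt s$ and $(d-j)p\le s$. By Theorem~\ref{thm:density}(i) in dimension $d-j$, a given vertex stays healthy in its fiber with probability at least $(1-p)/2$. Since $s\le d$,
$$
\frac{1-p}2\ge\frac12\left(1-\frac{s-3\sqrt s}{s}\right)=\frac3{2\sqrt s}>\frac1j.
$$
The processes in different fibers are independent. Therefore $W\cap(\Z^j\times\{0\})$ contains an independent site percolation of density greater than $1/j$. For large $s_0$ this has an infinite component, by Lemma~\ref{lem:perc}(i).
\end{proof}

For strict majority we cannot afford to lose a dimension, so we replace the fibers by slabs.

\begin{lemma}\label{lem:small}
There is an absolute constant $c>0$ such that $p_c(\Z^d,d+1)\ge c/d$ for all $d\ge3$.
\end{lemma}
\begin{proof}
Let $\Sigma=\{0,1,2,3\}^2\times\Z^{d-2}$ and $R=\{0,1,2,3\}^2\times\{0\}$. Run the process with threshold $d+1$ from the initial set $A_0\cup(\Z^d\setminus\Sigma)$. In this proof, $S\subseteq\Sigma$ is the set of vertices that this process newly infects, and $f_x,l_x$ refer to this process. For $x\in S$, let $a_x$, $o_x$ and $h_x$ be the numbers of neighbors of $x$ that lie in $A_0\cap\Sigma$, that lie outside $\Sigma$, and that stay healthy, respectively.

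For $x\in S$ we have $a_x+o_x+f_x\ge d+1$, and so $l_x+h_x\le d-1$. By invariance under translations of the last $d-2$ coordinates, the sums of $f_x$ and of $l_x$ over $S\cap R$ have the same expectation. Hence
\begin{equation}\label{eq:slab}
2\,\ee|S\cap R|\le\ee\sum_{x\in S\cap R}(a_x+o_x-h_x).
\end{equation}
The sum of $o_x$ over $S\cap R$ counts the pairs consisting of a row or column of $R$ and an endpoint of it that lies in $S$. At most $|S\cap R|/4$ rows and at most $|S\cap R|/4$ columns are contained in $S$, and together they account for at most $|S\cap R|$ pairs. For any other pair, follow the line from the endpoint until it first leaves $S$. This gives a directed edge from a vertex $x\in S\cap R$ to a vertex counted by $a_x$ or by $h_x$, and different pairs give different directed edges. Thus
$$
\sum_{x\in S\cap R}o_x\le|S\cap R|+\sum_{x\in S\cap R}(a_x+h_x).
$$
Substituting in \eqref{eq:slab}, we obtain
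$$
\ee|S\cap R|\le2\,\ee\sum_{x\in S\cap R}a_x\le2\cdot16\cdot2dp=64dp.
$$
Consequently all of $R$ stays healthy in this process with probability at least $1-64dp-16p\ge1-80dp$. This event depends only on $A_0\cap\Sigma$, and it implies $R\subseteq W$.

Declare $v\in\Z^2$ open if the translate of this event by $(3v,0)$ occurs. The slabs of two sites at distance at least $2$ are disjoint, and the squares of two neighboring sites intersect. If $80dp\le\epsilon_0$, then by Lemma~\ref{lem:perc}(ii) there is an infinite open component with positive probability. The corresponding squares form an infinite connected subset of $W$. We may therefore take $c=\epsilon_0/80$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C=\max\{2000,\sqrt{s_0}\}$. The upper bound follows from Theorem~\ref{thm:density}(ii). Since $W$ increases with $r$, Lemma~\ref{lem:small} gives $p_c(\Z^d,d+s)\ge c/d$ for every $s\ge1$. The bound $p_c(\Z^d,d+s)\ge(s-C\sqrt s)/d$ follows from Lemma~\ref{lem:large} if $s\ge s_0$, and it is trivial if $s<s_0$.
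\end{proof}

\section{Discussion and Open Problems}
Question 1. Is $p_c(\Z^d,d+1)$ of order $1/d$?

The logarithm in our upper bound comes from Lemma~\ref{lem:poor}, and it reflects a real limitation of traps. They make use only of those vertices ahead of the front that are infected initially. If $dp\le(1-\epsilon)\log d$, then a vertex has on average about $d^{\epsilon}$ or more lower neighbors $y$ with $u^\sigma(y)=0$, and none of these can be infected from behind. To go below $\log d/d$, one would have to use the vertices that become infected just ahead of such a $y$. A related problem is to find the second-order term of $p_c(\Z^d,d+s)$ for $s\gg\log d$.

Question 2. Is the final density a discontinuous function of $p$ when $d$ is large and $r=d+1$?

The simulations in \cite{PR} indicate a jump already for $d=4$. By Theorem~\ref{thm:density}, the density of $W$ falls from nearly $1$ to at most $e^{-d^2}$ within an interval of length $O(\log d/d)$. Our arguments do not describe what happens inside this interval.

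\end{document}
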